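# Elliptic Selberg transformations with two adjoints: the Brodie and Kutasov–Lin conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gauge theory dualities predict dimension-changing transformations of elliptic Selberg integrals with arbitrarily many parameters, in three families: $A_k$, $D_{k+2}$ and $E_7$. We prove the $D_{k+2}$ transformation for all odd $k$ and all ranks. We show that the conjectured transformation is false for every even $k$, and false for $E_7$. For even $k$ we prove a corrected transformation.

## 1. Results

The compound determinant identity of Ishikawa, Ito and Okada [1] comes from $q$-Selberg integrals with arbitrarily many parameters. There its columns correspond to unions of strings $a,at,at^2,\dots$, the leading poles of such integrals. The underlying question is what replaces Selberg's evaluation when there are too many parameters for a product formula.

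One answer is a determinant formula, now known at the elliptic level [2]. Another is a transformation that exchanges each pole configuration with its complement. This is an analytic counterpart of the pairing of complementary minors used in [1], and it is the subject of this paper.

Let $|p|,|q|<1$, $\kappa=pq$, and
$$\Gamma(z)=\prod_{i,j\ge0}\frac{1-p^{i+1}q^{j+1}/z}{1-p^iq^jz}.$$
Fix a list $\mathcal X$ of couplings from the following table.

| Type | $\mathcal X$ | Relations | $H$ | $d$ | $\tau$ |
|---|---|---|---|---|---|
| $A_k$, $k\ge1$ | $x$ | $x^{k+1}=\kappa$ | $\sum_{i=0}^{k-1}x^i$ | $k$ | $x^2$ |
| $D_{k+2}$, $k\ge2$ | $x,y$ | $x^{k+1}=xy^2=\kappa$ | $(1+y+y^2)\sum_{i=0}^{k-1}x^i$ | $3k$ | $x$ |
| $E_7$ | $w^2,w^3$ | $w^9=\kappa$ | $(1-w^{30})/P$ | $30$ | $w$ |

Here
$$P=\sum_m P_m\,m=1-\kappa-\sum_{m\in\mathcal X}(m-\kappa/m),$$
and $P,H$ lie in the group ring of $\mathbb C^*$. In each case $H$ is a sum of $d$ monomials. Put $T=\tau^d$, and let a bar invert monomials. Then $PH=1-T$ and $T\bar H=\kappa H$.

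Let $s_1,\dots,s_F,u_1,\dots,u_F$ satisfy the balancing condition $\prod_\alpha s_\alpha u_\alpha=\kappa^F\tau^{-N}$. For $\ell\in\mathbb Z$ put
$$\Delta(z)=\frac{\prod_{m\in\mathcal X}\Gamma(mz)\Gamma(m/z)}{\Gamma(z)\Gamma(1/z)},\qquad \varphi_\ell(z)=z^\ell\prod_\alpha\Gamma(s_\alpha z)\Gamma(u_\alpha/z),$$
$$\gamma=(p;p)_\infty(q;q)_\infty\prod_{m\in\mathcal X}\Gamma(m),\qquad W_\ell=\gamma^N\prod_{i=1}^N\varphi_\ell(z_i)\prod_{i<j}\Delta(z_i/z_j).$$
Define
$$I_N(s,u;Z)=\frac1{\gamma N!}\int_{z_1\cdots z_N=Z}W_0\prod_{i=1}^{N-1}\frac{dz_i}{2\pi iz_i}$$
on the unit torus when $|s_\alpha|,|u_\alpha|<1=|Z|$, and elsewhere by analytic continuation. This is the superconformal index of $SU(N)$ gauge theory with $F$ flavours and one adjoint field for each element of $\mathcal X$.

Set
$$\tilde N=dF-N,\qquad \tilde s_\alpha=\frac{\kappa}{Tu_\alpha},\qquad \tilde u_\alpha=\frac\kappa{s_\alpha},$$
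$$Z_*=\prod_\alpha\prod_{m\in H}u_\alpha m,\qquad M=\prod_{\alpha,\beta}\prod_{m\in H}\Gamma(ms_\alpha u_\beta).$$
The conjectured transformation is
$$I_N(s,u;Z)=M\,I_{\tilde N}(\tilde s,\tilde u;Z_*/Z).\tag{$*$}$$
Rescaling the variables on each side to have product $1$ gives its usual form. The transformation is an involution up to such a rescaling.

In type $D$ the conjecture takes $y=x^{k/2}$. For even $k$ the relations have a second component, $y=-x^{k/2}$.

**Theorem A.** *Let $F\ge2$ and $0<N<dF$. Then $(*)$ holds in type $D_{k+2}$ for every odd $k$. It also holds for every even $k$ when $y=-x^{k/2}$, and in type $A_k$.*

**Theorem B.** *Let $F\ge3$. Then $(*)$ is false*

1. *in type $D_{k+2}$ with $k$ even and $y=x^{k/2}$, whenever $N,\tilde N>5k/2$;*
2. *in type $E_7$, whenever $N,\tilde N\ge24$.*

**Previous work.** The three dualities were proposed by Kutasov and Schwimmer [3], Brodie [4], and Kutasov and Lin [5]. Their index identities were formulated in [6, 7, 8]. Rains [9] proved type $A_1$. Type $A_k$ at finite rank is treated in the recent preprint [10], and I claim no novelty for that case.

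For two adjoints, the evidence I know of consists of anomaly matching, consistency under deformations, agreement at large rank [8], and tests in three dimensions for odd $k$ [11]. Intriligator and Nardoni [12] found puzzles for even $k$ and for $E_7$, and [11] left those cases undecided because of higher-order poles. To my knowledge, type $D$ of Theorem A and all of Theorem B are new.

**Method.** We expand both sides in residues and encode residues of all orders in a lattice vertex algebra. Locally the poles are governed by a quiver without loops, which we mutate. Each mutation changes the residue vector by a unipotent operator. After averaging over a finite group, the integrand cannot detect this operator, because the residues of an elliptic function sum to zero.

I have drawn on residue factorization [13], duality as vortex wall-crossing [14], wall-crossing in vertex algebras [15], green sequences [16], and the mutation sequence for an oriented cycle [17]. The proofs use none of their results. They assume only basic complex analysis and standard facts on lattice vertex algebras [18].

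## 2. Residue expansions

Let $S$ and $\Lambda$ be the monoid and the group generated by $p,q,\mathcal X$. Let $\Lambda_1$ be the group generated by $\mathcal X$.

Call a compact set $\Omega\subset\mathbb C$ bounded by circular arcs *admissible* if:

- its interior contains $0$ and every $u_\alpha$;
- it omits every $1/s_\alpha$;
- $m\Omega\subset\operatorname{int}\Omega$ for $m\in S\setminus\{1\}$.

Such sets exist when $1\notin s_\alpha u_\beta S$ for all $\alpha,\beta$. Take a small central disc, and small discs about the remaining points $u_\alpha m$ with $m\in S$, with relative radii increasing as $|m|$ decreases. Put
$$I_{N,\ell}=\frac1{N!}\int_{(\partial\Omega)^N}W_\ell\prod_i\frac{dz_i}{2\pi iz_i}.$$

This does not depend on $\Omega$. Indeed, intersections of admissible sets are admissible, and for $\Omega'\subset\Omega$ we may interpolate through $\Omega'\cup(\Omega\cap\{|z|\le\rho\})$. For a small change of $\rho$, the variables can be moved one at a time without crossing a pole.

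In the initial domain, $\gamma I_N=\sum_\ell I_{N,\ell}Z^{-\ell}$. The part with $\ell\ge0$ is the integral of $W_0/(1-z_1\cdots z_N/Z)$. Shrinking $\Omega$ continues it in all parameters, with poles in $Z$ only at products of $N$ points of $\bigcup u_\alpha S$. The substitution $z\mapsto1/z$ treats $\ell<0$. Hence $(*)$ follows from
$$I_{N,\ell}(s,u)=MZ_*^\ell\, I_{\tilde N,-\ell}(\tilde s,\tilde u)\qquad(\ell\in\mathbb Z).\tag1$$

By analytic continuation we may make the following assumptions. The numbers $p,q,x$ (or $p,q,w$) are positive, and $\log p/\log q$ is a quadratic irrational. The arguments of the $s_\alpha,u_\alpha$ are generic subject to balancing. Then
$$G=\Lambda/\langle p,q\rangle=\Lambda_1/\langle\kappa\rangle$$
is a finite group.

A *configuration* is a multiset of $N$ points of $\bigcup u_\alpha S$. Its *residue* is the integral of $W_\ell\prod dz_i/2\pi iz_i$ over the corresponding small circles, divided by the factorials of the multiplicities.

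**Lemma 1.**

(a) *$I_{N,\ell}$ is the absolutely convergent sum of these residues.*

(b) *Let $Z_0\in\Lambda\prod u_\alpha^{\mu_\alpha}$, where the integers $\mu_\alpha$ are not all equal. For every $\ell$, the principal part of $I_N$ at $Z_0$ determines the sum of the residues of the configurations with product $Z_0$.*

*Proof.* (a) Compare each term $\log|1-v|$ of $\log|\Gamma|$ with $\max(0,\log|v|)$, and sum by the midpoint rule. At relative distance at least $\varepsilon$ from the poles, this gives
$$\log|\Gamma(z)|\le-\frac{\log^3|z/\sqrt\kappa|}{6\log p\log q}+O\big((1+|\log|z||)\log(2/\varepsilon)\big).$$
The resulting bound for $1/\Gamma(z)\Gamma(1/z)$ holds everywhere, as this is a product of two theta functions.

For large $R$, take the central radius in $[e^{-R-1},e^{-R}]$, and take relative radius $R^{-4}(1-\log|m|)$ at $u_\alpha m$. Only $O(R^2)$ elements of $\Lambda$ are relevant, and their distinct log-moduli are $\gg1/R$ apart. So the central radius can be chosen to keep all arguments at relative distance $\gg R^{-4}$ from the poles.

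With $\zeta_i=\log|z_i|$, balancing now gives
$$\log|W_\ell|\le-C\Big(N\sum_i\zeta_i^2-\sum_{i<j}(\zeta_i-\zeta_j)^2\Big)+O(R\log R),\qquad C=\frac{-\log\tau}{2\log p\log q}>0.$$
The expression in parentheses equals $(\sum\zeta_i)^2$, and the $\zeta_i$ are bounded above. So any term with a variable of modulus about $e^{-R}$ is $O(e^{-CR^2/2})$. There are only polynomially many terms. Thus the contributions involving the central circle tend to zero, and the series converges absolutely.

(b) The sum in question is $Z_0^\ell\pi(\ell)$ for a polynomial $\pi$. The part $\ell<0$ of $I_N$ is regular at $Z_0$, because $\mu$ is not constant. Hence $\gamma I_N$ has the principal part of $\sum_{\ell\ge0}\pi(\ell)(Z_0/Z)^\ell$, and this determines $\pi$. ∎

By $z\mapsto1/z$, the lemma also holds for *outer* configurations. These lie in $\bigcup s_\alpha^{-1}S^{-1}$ and use clockwise circles.

## 3. The vertex algebra

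On the free abelian group with basis $e_m,\omega_m$ ($m\in\Lambda$), define an even symmetric form by
$$(e_m,e_{m'})=\operatorname{ord}_{z=m'/m}\Delta(z),\qquad(\omega_m,e_{m'})=\operatorname{ord}_{z=m'/m}\Gamma(1/z),\qquad(\omega_m,\omega_{m'})=0.$$
Write $b[m]$ for the translate of $b$ by $m$, and put $\omega=\omega_1$.

Call $b$ *diagonal* if it involves only indices in $\Lambda_1$. On diagonal elements define a second bilinear form:
$$\langle e_m,e_{m'}\rangle=-P_{m'/m},\quad\langle\omega_m,e_{m'}\rangle=\delta_{m,m'},\quad\langle e_m,\omega_{m'}\rangle=-\delta_{\kappa m,m'},\quad\langle\omega_m,\omega_{m'}\rangle=0.$$
Then $\langle b,a\rangle=-\langle a,b[\kappa]\rangle$. Since $\Delta(z)=\prod_m\Gamma(m/z)^{-P_m}$, we have
$$(b,a[p^iq^j])=\sum_r\langle b,a[\kappa^r]\rangle\,(1-\mathbf 1_{i\ge r}-\mathbf 1_{j\ge r}).\tag2$$

Let $\hat L$ be the multiplicative group generated by the $e_m$, the $\omega_m$ and a central sign $-1$, subject to $ab=(-1)^{(a,b)}ba$ and
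$$e_me_{\kappa m}=-e_{pm}e_{qm}.\tag3$$
The vectors $e_m+e_{\kappa m}-e_{pm}-e_{qm}$ are linearly independent and lie in the radical. So $\hat L$ is a central extension by $\pm1$ of the quotient lattice $L$. Put $a'=-a^{-1}$.

Let $\mathsf V$ be the lattice vertex algebra of $\hat L$. It is graded by *charge* in $L$ and by oscillator degree. For $b_i\in\hat L$ and $|t_1|>|t_2|>\cdots$,
$$\prod_{i=1}^rY(b_i,t_i)\,b_0=\prod_{i<j}(t_i-t_j)^{(b_i,b_j)}\prod_it_i^{(b_i,b_0)}\exp\Big(\sum_{i}\sum_{n\ge1}\frac{b_i(-n)t_i^n}n\Big)b_1\cdots b_rb_0.\tag4$$
The zero modes $v_{(0)}=\operatorname{Res}_tY(v,t)$ are derivations. For $a,b\in\hat L$, the vector $a_{(0)}b$ is $0$ if $(a,b)\ge0$, and is $ab$ if $(a,b)=-1$.

We use three further gradings.

- The *class* of a charge is its image modulo translations by $p$ and $q$.
- The number $\xi$ is given by $\xi(e_m)=1$ and $\xi(\omega_m)=0$.
- The *degree* is given by $\deg e_m=\deg m$ and $\deg\omega_m=0$, where $\deg:\Lambda\to\mathbb Q$ is the homomorphism sending $p$ and $q$ to $1$.

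We allow infinite sums that are *bounded*: in each class, only finitely many charges occur below any given degree.

**Lemma 2.** *There is a linear functional $\mathcal W_\ell$ on the part of $\mathsf V^{\otimes F}$ with one $\omega$ in each factor and total $\xi=N$, with the following property. Apply operators $Y(b_i,t_i)$ to $\omega^{\otimes F}$, the $i$th acting in factor $\alpha_i$. Here $b_i=e_{m_i}$ if $\epsilon_i=1$, and $b_i=e'_{m_i}$ if $\epsilon_i=-1$. Then $\mathcal W_\ell$ returns the Laurent expansion of*
$$\prod_i\gamma\,\varphi_\ell(z_i)^{\epsilon_i}\prod_{i<j}\Delta(z_i/z_j)^{\epsilon_i\epsilon_j},\qquad z_i=u_{\alpha_i}m_ie^{t_i}.\tag5$$

*Proof.* First omit relation (3). Divide (5) by the rational prefactors in (4). The quotient is a unit power series.

Apart from its constant term, the logarithm of this quotient is a sum of linear and quadratic expressions in the signed power sums $\sum\epsilon_it_i^n$ at each point $u_\alpha m$. By (4), a power series in these sums is exactly a functional on the oscillator space.

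The constant terms are compatible with the relations of the group. Interchanging two operators gives the sign $(-1)^{(b_i,b_j)}$. Cancelling $e_me_m'$ gives $-1$, since $\Delta(e^t)\sim-\gamma^2t^2$.

It remains to check (3). Put $\delta g(z)=g(z)g(\kappa z)/g(pz)g(qz)$. From $\delta\Gamma=-1/z$ and balancing,
$$\delta\Delta=\tau^{-1},\qquad\delta\varphi_\ell=\tau^N.\tag6$$
Let $z\to1$ in $\delta\Delta(z)\,\delta\Delta(z/q)=\tau^{-2}$. As $\Delta$ has a simple zero at $q$, we get $\Delta(\kappa)/\Delta(p/q)=-\tau^{-2}$.

So replacing two positive points $pz,qz$ by $z,\kappa z$ multiplies (5) by $\tau^N\tau^{2-N}(-\tau^{-2})=-1$. This holds for every $z$ and in the presence of arbitrary other insertions. Hence the functional respects (3) and the corresponding relations among oscillators. ∎

## 4. Mutation

### 4.1 Seeds

A *vertex* is a diagonal $a\in\hat L$ with
$$\langle a,a[\kappa^r]\rangle=\delta_{r1}-\delta_{r0},\qquad a\,a[\kappa]=-a[p]a[q].$$
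Each $e_m$ with $m\in\Lambda_1$ is a vertex. If $a$ is a vertex, so is $a'$. If moreover $\langle b,a[\kappa^r]\rangle=\delta_{r0}$, then $ab$ is a vertex exactly when $b$ is. For the sign, use $(b,a[\kappa])=-1$ and $(b[p],a[q])=0$.

A *seed* is a finite set $Q$ of vertices with linearly independent classes, together with a diagonal element $f$, the *framing*. For distinct $b,a\in Q\cup\{f\}$, draw $\langle b,a[\kappa^r]\rangle$ arrows $b\to a[\kappa^r]$ whenever this number is positive.

We require a seed to admit a *height*. This is a real function with $h(a[p^iq^j])=h(a)+n(i+j)/2$, for some scale $n>0$, that increases strictly along arrows. The increase is the *weight* of the arrow.

The *particles* of $Q$ are the elements $a[p^iq^j]$ with $a\in Q$. By (2), if two particles have negative pairing, their order in height is strict and independent of $h$. The same holds for a particle and $f$.

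A charge determines, for each vertex, the multiset of exponents $i$ and the multiset of exponents $j$. So each charge comes from only finitely many multisets of particles.

Let $A\subset Q$, and let $b$ be $f$ or a particle of $Q\setminus A$. Define
$$\nu_A(b)=\prod_{h(a)>h(b)}\exp(a_{(0)})\;b,\qquad\nu^-_A(b)=\Big(\prod_{h(a)<h(b)}\exp(a_{(0)})\Big)^{-1}b.$$
The products run over particles of $A$, with higher particles on the left.

A monomial contributes only if each of its particles is joined to $b$ by a monotone chain of negative pairings. Otherwise some factor commutes through to $b$ and kills it. Thus both vectors are independent of $h$. The first is bounded if $\xi>0$ on $A$, and the second is bounded if $\xi<0$ on $A$.

The initial seed is $Q_0=\{e_m:m\in\Lambda_1/\langle\kappa\rangle\}$, with $h(e_m)$ proportional to $\deg m$. Write $\nu=\nu_{Q_0}$. Lemmas 1 and 2 give
$$I_{N,\ell}=\mathcal W_\ell\big(\nu(\omega)^{\otimes F}\big),\tag7$$
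where we always retain only the terms with total $\xi=N$.

### 4.2 Mutating one vertex

For a vertex $a$ with $\xi(a)>0$, put
$$J^p_{a,r}=\sum_{i\in\mathbb Z}\big(a[p^{i+r}]a[p^i]^{-1}\big)_{(0)},\qquad\mathcal U_a=\exp\sum_{r\ge1}\frac{J^p_{a,r}+J^q_{a,r}}r,$$
with $J^q$ defined likewise. By (2), each $J$ is a finite sum on any vector of $\mathsf V$, and every $J^p$ commutes with every $J^q$. The $J$'s preserve class and raise degree. So $\mathcal U_a$ is an automorphism on bounded sums. It commutes with translation by $p$ and $q$.

Let $A$ be a set of vertices with $\xi>0$, and put $A'=\{a':a\in A\}$. Let $\mathcal U$ be a product of operators $\mathcal U_a$, where each $a$ has charge in the span of the particles of $A$. We say that $\mathcal U$ *carries $b$ to $b^*$* if
$$\nu_A(b)=\mathcal U\,\nu^-_{A'}(b^*).$$

**Lemma 3.** *Let $A=\{a\}$. If $\langle b,a[\kappa^r]\rangle\le0$ for all $r$, then $\mathcal U_a$ carries $b$ to $b$. If $\langle b,a[\kappa^r]\rangle=\delta_{r0}$, then it carries $b$ to $ab$.*

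*Proof.* In the first case, (2) shows that every $J$ kills $b$ and that $\nu_A(b)=\nu_{A'}^-(b)=b$.

In the second case, the relations among the $a[p^iq^j]$ let us write them as $\psi_i\chi_j$, where distinct symbols $\psi_i,\chi_j$ anticommute. By (2), $b$ behaves as the state of two fermionic Fock spaces in which exactly the negative indices are occupied. The relevant zero modes act by multiplication when the pairing is $-1$, and by zero otherwise. Hence they are the usual fermion bilinears. In particular $J^p_{a,r}=\sum_i\psi_{i+r}\psi_i^*$.

Put
$$\Psi=\sum_{i\ge0}\psi_i,\quad \Xi=\sum_{j\ge0}\chi_j,\quad\Psi^*=\sum_{i\le0}\psi_i^*,\quad \Xi^*=\sum_{j\le0}\chi^*_j.$$
Each of these has square zero, so
$$\nu_A(b)=b+\Psi\Xi\,b,\qquad\nu^-_{A'}(ab)=ab+\Xi^*\Psi^*ab.$$

On each one-particle space, $\mathcal U_a$ acts as $(1-\mathsf s)^{-1}$, where $\mathsf s v_i=v_{i+1}$. It therefore sends $v_0\wedge v_{-1}\wedge\cdots$ to $(\sum_{i\ge0}v_i)\wedge v_{-1}\wedge\cdots$. Its inverse sends $v_{-1}\wedge v_{-2}\wedge\cdots$ to
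$$\bigwedge_{i<0}(v_i-v_{i+1})=\Psi^*(v_0\wedge v_{-1}\wedge\cdots).$$
Thus $\mathcal U_a(ab)=\Psi\Xi\,b$ and $\mathcal U_a^{-1}b=\Xi^*\Psi^*ab$, as required. ∎

### 4.3 Composing mutations

Intermediate seeds contain vertices with both signs of $\xi$. To handle them, we use an auxiliary integer $\lambda\ge0$. Let $|\lambda\rangle$ be the vacuum vector of the $\mathsf V$-module in which each $Y(b,t)$, $b\in\hat L$, is multiplied by $t^{\lambda\xi(b)}$.

Define $\mathcal N(Q,f)$ by applying to $|\lambda\rangle$ the height-ordered product of $Y(f,1)$ and the operators $\exp(a_{(0)})$, for all particles $a$ of $Q$. This is independent of the height.

We regard $\mathcal N$ as a *germ*. Two families are identified if each component of fixed charge and oscillator degree agrees for all large $\lambda$. Each charge component involves a finite set of lattice generators, independent of $\lambda$. The $J$'s do not depend on $\lambda$ and kill $|\lambda\rangle$. So the $\mathcal U_a$ act on bounded germs.

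**Lemma 4.**

(a) *If $\xi>0$ on $Q$, then $\mathcal N(Q,f)=Y(\nu_Q(f),1)|\lambda\rangle$. If $\xi<0$ on $Q$, the same holds with $\nu^-_Q$. The map $v\mapsto Y(v,1)|\lambda\rangle$ is injective and commutes with every $\mathcal U_a$.*

(b) *Let $(A\sqcup B,f)$ and $(A'\sqcup B^*,f^*)$ be seeds. Suppose that, for every $b\in B\cup\{f\}$, the operator $\mathcal U$ carries $b$ to $b^*$ and $h(b^*)=h(b)$. If either of the two germs is bounded, then both are, and*
$$\mathcal N(A\sqcup B,f)=\mathcal U\,\mathcal N(A'\sqcup B^*,f^*).$$

*Proof.* We first prove (b). Move all factors belonging to $A$ to the right. By conjugation, every other $b$ is replaced by $\nu_A(b)$. The moved factors fix $|\lambda\rangle$, since $\xi>0$ on $A$.

In the second seed, move the factors belonging to $A'$ to the left. This replaces $b^*$ by $\nu^-_{A'}(b^*)$. On charge $c$, the operator $a'_{(0)}$ raises oscillator degree by $\lambda\xi(a)+(a,c)-1$, which tends to infinity. So terms containing a moved zero mode have zero germ. Both rearrangements are finite in each charge.

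Since $\mathcal U$ is an automorphism fixing $|\lambda\rangle$, it maps the second remaining expression to the first, separately for each multiset of particles of $B$. Only finitely many such multisets occur in a given coset of the lattice spanned by the particles of $A$, and $\mathcal U$ preserves these cosets. Summing over cosets proves (b).

Taking $B$ empty in the same rearrangements gives the formulas in (a). The components of $Y(v,1)|\lambda\rangle$ are polynomials in $\lambda$. At $\lambda=0$ they give $e^\partial v$, where $\partial$ is the translation operator. This determines $v$. ∎

### 4.4 Mutating a cycle

An *$n$-cycle*, $n\ge2$, is a sequence of vertices with $a_{i+n}=a_i[\kappa]$ and
$$\sum_j\langle a_i,a_{i+j}\rangle X^j=-(1-X)(1+X^{n-1}).$$
We assume that $a_0,\dots,a_{n-1}$ have independent classes and positive $\xi$. Put $\sigma_b=\sum_i\langle b,a_i\rangle X^i$.

**Lemma 5.** *For $A=\{a_0,\dots,a_{n-1}\}$ there is a single operator $\mathcal U$ that carries*

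- *$b$ to $b$ if $\sigma_b=0$ (type 0);*
- *$b$ to $a_jb$ if $\sigma_b=X^j-X^{j+1}$ (type 1 at $a_j$);*
- *$b$ to $a_{j+n-2}\cdots a_{j+1}a_jb$ if $\sigma_b=X^j$ (type 2 at $a_j$).*

*It is a product of operators $\mathcal U_a$ in which each $a$ is a product of $a_i$'s.*

*Proof.* Type 0 is clear. Otherwise assume $0\le j<n$, and use $b$ as the framing. In the first and last seeds take
$$h(a_i)=i,\qquad h(a_i')=i+1-n,\qquad h(b)=j-\tfrac12.$$
If $n=2$, the two vertices are not joined. Mutate both, using Lemmas 3 and 4.

For $n\ge3$, put $g=a_{n-1}a_{n-2}$ and make three moves.

1. Mutate $a_{n-1}$. This replaces $a_{n-2}$ by $g$. Now $a_0,\dots,a_{n-3},g$ is an $(n-1)$-cycle, and $a'_{n-1}$ has type 1 at $g$.
2. Mutate this cycle, by induction. This replaces $a'_{n-1}$ by $ga'_{n-1}=a_{n-2}$.
3. Mutate $a_{n-2}$. This replaces $g'$ by $a_{n-2}g'=a'_{n-1}$.

The final set of vertices is $A'$.

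To follow the framing, use $\sigma_{a_ib}=\sigma_b-X^i(1-X)(1+X^{n-1})$. A framing of type 1 changes exactly once, to $a_jb$, and then has $\sigma=X^{j+n}-X^{j+n-1}$. This happens in move 1 if $j=n-1$, in move 3 if $j=n-2$, and otherwise in move 2. For type 2, the values of $\sigma$ are as follows.

| Start | After move 1 | After move 2 | After move 3 |
|---|---|---|---|
| $1$ | unchanged | $X^{n-2}-X^{n-1}+X^{2n-3}$ | $X^{2n-2}$ |
| $X^j$, $0<j<n-1$ | unchanged | $X^{j+2n-2}$ | unchanged |
| $X^{n-1}$ | $X^n-X^{2n-2}+X^{2n-1}$ | $X^{3n-3}$ | unchanged |

Each step is covered by Lemma 3 or by induction, and the final framing is the one stated.

In the two middle seeds take $h(g)=n-2$ and $h(g')=0$. Give the vertex outside the short cycle the height $n-\frac94$, and keep the other heights above. All arrows then have positive weight, as one reads off from $\sigma$. So Lemma 4 applies to each move. ∎

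## 5. Proof of Theorem A

In the cases of Theorem A, the monomials of $H$ are distinct. Put $\omega^\vee=(\prod_{m\in H}e_m)\,\omega$, with each $m$ placed to the left of its divisors in $S$. All such orders give the same element, since $(e_m,e_{m'})=0$ unless $m/m'\in S\cup S^{-1}$. Write $\nu^-=\nu^-_{Q_0'}$.

### Step 1: the local identity

We construct a product $\mathcal U$ of operators $\mathcal U_a$, each $a$ being a product of $e_m$'s, such that
$$\nu(\omega_m)=\mathcal U\,\nu^-(\omega^\vee[m])\qquad\text{for all }m\in\Lambda_1.\tag8$$
In type $A_k$ this is Lemma 5 with $n=k+1$.

In type $D$, the hypothesis of Theorem A says precisely that $y\notin\langle x\rangle$. Let $m$ run over $\langle x\rangle$ and $l$ over $y\langle x\rangle$. Put $g_l=e_{ly}e_l$. Use the scale $n=k+1$ and the homomorphism $h$ with $h(x)=1$ and $h(y)=k/2$.

Since $P=(1-x)(1-y+y^2)$ and $y^2=x^k$, each row below consists of two $n$-cycles.

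| Seed | First cycle, with heights | Second cycle, with heights |
|---|---|---|
| 0 | $e_m$: $h(m)$ | $e_l$: $h(l)$ |
| 1 | $g_l$: $h(l)$ | $e'_m$: $h(m)-k$ |
| 2 | $e_l$: $h(l)-k/2$ | $g'_l$: $h(l)-k$ |
| 3 | $e'_m$: $h(m)-3k/2$ | $e'_l$: $h(l)-3k/2$ |

Mutating the first cycle leads from each row to the next:

- $e_l$ has type 1 at $e_{ly}$, and becomes $g_l$;
- $e'_{ly}$ has type 1 at $g_l$, and becomes $g_le'_{ly}=e_l$;
- $g'_l$ has type 1 at $e_l$, and becomes $e_lg'_l=e'_{ly}$.

In each row, all arrows have weight $1$ or $k/2$. The next table follows the framings. Each entry gives the type, the height used in that move, and the resulting value of $\sum_{v\in\Lambda_1}\langle f,e_v\rangle v$.

| Framing | Move 1 | Move 2 | Move 3 |
|---|---|---|---|
| $\omega_1$ | type 2 at $e_1$; $-\frac12$; $y-y^3+y^4$ | type 2 at $g_y$; $\frac{k-1}2$; $y^6$ | type 0; $\frac{k-1}2$; $y^6$ |
| $\omega_y$ | type 0; $\frac{k-1}2$; $y$ | type 2 at $g_y$; $\frac{k-1}2$; $y^3-y^4+y^6$ | type 2 at $e_{y^3}$; $k-\frac12$; $y^7$ |

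The final framings are $\omega^\vee$ and $\omega^\vee[y]$. The same operators work for their translates by powers of $x$, because the operator in Lemma 5 does not depend on $j$. Lemma 4 now gives (8).

### Step 2: averaging

Take the $J$'s occurring in $\mathcal U$, together with their translates under $G$. Form the free Lie algebra on these symbols, graded by the amount they raise degree, and complete it. The group $G$ acts on it, and $\mathcal U=\exp\mathcal A$ for an element $\mathcal A$ of it.

*We can choose $\mathcal A$ to be $G$-invariant.* Every translate $g\mathcal U$ also satisfies (8). So $\mathcal B_g=\log(\mathcal U^{-1}\cdot g\mathcal U)$ kills all the vectors $\nu^-(\omega^\vee[m])$.

Suppose $\mathcal A$ is invariant below degree $D$. Then $\mathcal B_g$ begins with $g\mathcal A_D-\mathcal A_D$. Replacing $\mathcal U$ by
$$\mathcal U\exp\Big(|G|^{-1}\sum_g\mathcal B_g\Big)$$
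preserves (8) and makes $\mathcal A$ invariant through degree $D$. These replacements converge degree by degree.

### Step 3: the functional kills invariant operators

Let $\mathcal A$ act on $\mathsf V^{\otimes F}$ by the Leibniz rule. We claim that $\mathcal W_\ell\circ\mathcal A_D=0$ for every $D$.

Lie monomials containing both a $J^p$ and a $J^q$ act as zero. By symmetry, consider a monomial in the $J^q$. It acts as $\sum_jv[q^j]_{(0)}$, where $v$ lies in the vertex subalgebra generated by the elements $a[q^{i+r}]a[q^i]^{-1}$. In particular $v[p]=v$. The sum of its $G$-translates is therefore
$$\sum_{m\in\Lambda/\langle p\rangle}v[m]_{(0)}.\tag9$$

By (4), $v$ is a finite combination of coefficients of products of the fields $Y(e_m,t)$ and $Y(e_m',t)$ applied to the vacuum. Fix a vector $\mathbf v$ in the domain of $\mathcal W_\ell$. In (5), insert the points of $v$ at $zme^t$, alongside the points of $\mathbf v$, and take the same coefficients. This defines a meromorphic function $\Phi(z)$ on $\mathbb C^*$.

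The new points come in pairs: a positive point at $q^r\zeta$ and a negative point at $\zeta$, with $r>0$. This has two consequences.

First, (6) gives $\Phi(pz)=\Phi(z)$. Second, the $s_\alpha$ produce no poles, since $\Gamma(s_\alpha q^r\zeta)/\Gamma(s_\alpha\zeta)$ is holomorphic. So all poles of $\Phi$ lie in $\bigcup u_\alpha\Lambda$.

By associativity of vertex operators, the expansion of $\Phi$ at $z=u_\alpha me^t$ is $\mathcal W_\ell(Y(v[m],t)\mathbf v)$, with the field acting in factor $\alpha$. So applying (9) to $\mathbf v$ and then $\mathcal W_\ell$ gives the sum of all residues of $\Phi\,dz/z$ on the elliptic curve $\mathbb C^*/p^{\mathbb Z}$. That sum is zero, which proves the claim.

With (8), we conclude that, degree by degree,
$$\mathcal W_\ell\big(\nu(\omega)^{\otimes F}\big)=\mathcal W_\ell\big(\nu^-(\omega^\vee)^{\otimes F}\big).\tag{10}$$

### Step 4: identifying the right side

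The right side of (10) has $dF$ positive points, fixed at $u_\alpha m$ with $m\in H$, and $\tilde N$ negative points. Since $PH=1-T$, a negative point $z$ has the weight
$$\Big(\varphi_\ell(z)\prod_\alpha\prod_{m\in H}\Delta(z/u_\alpha m)\Big)^{-1}=z^{-\ell}\prod_\alpha\Gamma(\tilde s_\alpha z)\Gamma(\tilde u_\alpha/z).$$

To evaluate the factor from the fixed points, work in the group ring. Put $\mathbf s=\sum s_\alpha$, $\mathbf u=\sum u_\alpha$ and $V=H\mathbf u$. Define $\mathbf e(\sum n_mm)=\prod_{m\ne1}(1-m)^{-n_m}$. The factor is
$$Z_*^\ell\,\mathbf e\left(\frac{(\mathbf s-\kappa\bar{\mathbf u})V+(\mathbf u-\kappa\bar{\mathbf s})\bar V-PV\bar V}{(1-p)(1-q)}\right),$$
with the denominator expanded in nonnegative powers.

No sign arises here. With our ordering of $\omega^\vee$, the vanishing factors are $1-e^{-t_i}$ and $1-e^{t_j-t_i}$, with $i$ to the left of $j$. They match the prefactors in (4).

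By $PH=1-T$ and $T\bar H=\kappa H$, the numerator reduces to $H\mathbf{su}-\kappa\overline{H\mathbf{su}}$. So the factor is $Z_*^\ell M$.

Finally, the inverse in the definition of $\nu^-$ produces the order and the clockwise orientation of the outer residues. By Lemma 1(a), the right side of (10) sums to $MZ_*^\ell I_{\tilde N,-\ell}(\tilde s,\tilde u)$. Together with (7), this proves (1), and hence Theorem A. ∎

## 6. Proof of Theorem B

Write $k=2r$ in type $D$. The quiver of $Q_0$ has vertex set $G=\mathbb Z/n$, with framing arrow $f\to0$.

- In type $D$, $n=2r+1$. The arrows $i\to i+1$ and $i\to i+r$ have weights $1$ and $r$.
- In type $E_7$, $n=9$. The arrows $i\to i+2$ and $i\to i+3$ have weights $2$ and $3$.

We describe a class by its *ranks* $(N_0,\dots,N_{n-1})$, the numbers of particles at each vertex. Consider
$$\mathbf n=(\underbrace{2,\dots,2}_r,\underbrace{3,\dots,3}_r,1)\quad\text{in type }D,\qquad\mathbf n=(4,3,2,2,2,3,2,3,3)\quad\text{in type }E_7.$$
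These have sizes $5r+1$ and $24$. We show that $\mathbf n$ contributes to the left side of $(*)$ and has no counterpart on the right.

### 6.1 The class $\mathbf n$ occurs

**Lemma 6.** *The lowest-degree term of $\nu(\omega)$ in class $\mathbf n$ is $2b$ for some $b\in\hat L$.*

*Proof.* Suppose $\xi(a)>0$, and each member of the seed with an arrow into $a$ has exactly one such arrow and none back. Lemma 3 and bilinearity give the following mutation rule. Set $h(a')=h(a)-\eta$.

- An incoming arrow of weight $\alpha$ is reversed and gets weight $\eta-\alpha$.
- An outgoing arrow of weight $\beta$ is reversed and gets weight $n-\eta-\beta$.
- Each path of length two through $a$ creates an arrow of weight $\alpha+\beta$. Opposite arrows of total weight $n$ cancel.
- The new rank is $\sum_{b\to a}N_b-N_a$, where $N_f=1$.
- The number $\xi(a)$ is added to $\xi(b)$ for each $b\to a$, and then changes sign.

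If the new weights are positive, Lemma 4 shows that the lowest-degree term of $\mathcal N$ in the given class is unchanged. We may also use the inverse move at a vertex with $\xi<0$. It follows the same rule, with outgoing neighbours in the last two items. Vertices of rank zero may be deleted. Give the framing arrow weight $0.1$.

*Type $D$, $r\ge2$.* Mutate $v=r+1$ with $\eta=r+\frac12$. Its rank becomes $2$. The arrows $0\to1$, $0\to r$ and $r+2\to1$ cancel, and $r\to r+2$ appears.

The only arrows at $1$ are now $v\to1\to2$. The only arrows at $0$ are $f\to0$ and $2r\to0\to v$. Mutate $1$ and then $0$. Both get rank zero, so delete them.

What remains is the quiver for $r-1$, in the cyclic order $v,2,\dots,r,r+2,\dots,2r$. It is framed at $v$, its ranks are the vector $\mathbf n$ for $r-1$, and all $\xi$ are positive. The long cycle and the triangles again have weight $n$, and they span the rational cycle space. So the powers of $\kappa$ on the arrows also agree, after translating vertices. We may therefore choose new heights and repeat. We end with
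$$f\to a\Rightarrow b\Rightarrow c\Rightarrow a[\kappa],\qquad(N_a,N_b,N_c)=(2,3,1).\tag{11}$$

*Type $E_7$.* Make the following moves, deleting each vertex that reaches rank zero. Weights are in parentheses.

| Vertex | $\xi$ | Incoming | Outgoing | $\eta$ | New rank |
|---|---|---|---|---|---|
| 5 | 1 | 2 (3), 3 (2) | 7 (2), 8 (3) | 4 | 1 |
| 2 | 2 | 0 (2), 5 (1) | 4 (2), 7 (5) | 3 | 3 |
| 7 | 1 | 3 (4), 4 (3) | 1 (3), 2 (1) | 5 | 1 |
| 1 | 1 | 8 (2) | 7 (1) | 3 | 0 |
| 0 | 3 | 2 (1), 6 (3), $f$ (0.1) | 3 (3), 4 (4) | 4 | 2 |
| 6 | 4 | 0 (1) | 8 (2) | 2 | 0 |
| 3 | 3 | 5 (2), 7 (1), $f$ (3.1) | 0 (2), 8 (5) | 3.2 | 1 |
| 4 | 2 | 5 (3), 7 (2), $f$ (4.1) | 0 (1), 2 (4) | 4.2 | 1 |
| 8 | 2 | 0 (3), $f$ (8.1) | 3 (0.8) | 8.15 | 0 |
| 2 | 1 | 0 (3), $f$ (8.1) | 4 (0.8) | 8.15 | 0 |
| 3 | −3 | 0 twice (3.8) | 5 (1.2), 7 (2.2) | 4.8 | 1 |
| 4 | −2 | 0 twice (3.8) | 5 (1.2), 7 (2.2) | 4.8 | 1 |
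| 7 | −1 | 0 twice (6) | 3 (2), 4 (2) | 6.5 | 1 |

The surviving vertices $0,5,3,4,7$ have $\xi=4,1,2,1,1$. Renaming them in this order, the quiver is
$$f\to a\Rightarrow b\to\{g_1,g_2\}\to c\Rightarrow a[\kappa],\qquad N_a=2,\ \text{ all other ranks }1.\tag{12}$$

*The terminal seeds.* In (11) and (12) all $\xi$ are positive, and contributing particles have exponents $i,j\ge0$.

The particles with $i=0$ may be applied first. At most one of them lies at $a$, as in Lemma 3. In (11), at most two of them lie at $b$, because the Vandermonde polynomial in three variables belongs to the ideal $(t_1^2,t_2^2,t_3^2)$. The same holds for $j=0$.

So there is a unique charge of least possible degree. In each of the two directions, its exponents are $\{0,1\}$ at $a$, are $\{0,0,1\}$ at $b$ in (11), and are $0$ elsewhere. The particle $c$ must be reached from $f$, which forces the particles at $a$ to be $a$ and $a[\kappa]$.

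In (11), the choice $b,b,b[\kappa]$ contributes zero: after applying $a,b,b,c,a[\kappa]$, the oscillator degree would be $-1$. This leaves $b,b[p],b[q]$.

After taking the simple residue at $a$, the prefactors in (4) for (11) and (12) are, up to sign,
$$\frac{(t_1-t_b)(t_2-t_b)\,t_c^2\,(t-t_b)^2}{t_b^2t_1^2t_2^2\,(t_c-t_b)^2\,t\,(t-t_c)^2},\qquad\frac{t_c^2\,(t-t_b)^2}{t_b^2\prod_{i=1}^2(t_i-t_b)(t_c-t_i)\cdot t\,(t-t_c)^2},$$
in the region $|t_b|\ll|t_1|,|t_2|\ll|t_c|\ll|t|$. Each has degree $-5$ in five variables, so no oscillators survive. In both cases the residues in $t,t_c,t_1,t_2$ leave $2/t_b$. The lemma follows from Lemma 4(a). ∎

We also need classes for the other flavours. Take the $\mu$ terms of $H$ of lowest degree, where $0\le\mu\le3r+2$ in type $D$ and $0\le\mu\le11$ in type $E_7$. They all have degree less than $\deg\kappa$. So they form the unique configuration of least degree in their class.

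By $PH=1-T$, each new particle $e_m$ has pairing $-H_m\in\{-1,-2\}$ with the charge built from the lower levels. By (4), the lowest term of $\nu(\omega)$ in this class is thus of the form $b$ or $e_m(-1)b$, with $b\in\hat L$. Call these classes *small*.

### 6.2 The complementary class does not occur

Let $[H]$ be the class of $H$. We claim that no contributing outer configuration attached to $\tilde s_1$ has class $[H]-\mathbf n$, where positions are measured relative to $u_1$.

In type $D$, the entry of $[H]$ at $2r-1$ is $2$, while that of $\mathbf n$ is $3$.

In type $E_7$, we have $[H]=(4,3,3,4,3,4,2,4,3)$, so
$$[H]-\mathbf n=(0,0,1,2,1,1,0,1,0).$$
Chains of outer poles start in the class of $T/\kappa=w^{21}$, which is $3$, and move by $-2$ or $-3$. To leave class $3$ they must enter class $0$ or $1$. Both have rank zero. This proves the claim.

### 6.3 Different classes cannot cancel

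Let $\Theta$ be the fraction field of the holomorphic functions $g$ on $\mathbb C^*$ with $\log|g(\zeta)|\le O(1+\log^2|\zeta|)$. It contains all theta functions, their derivatives, and all meromorphic functions invariant under $\varsigma:\zeta\mapsto q\zeta$.

Let $\mathbb K$ be obtained from $\Theta$ by adjoining finitely many functions $(\zeta\partial_\zeta)^j\log\Gamma(c\zeta)$ with $j\ge1$. The next lemma is a standard type of argument in difference algebra.

**Lemma 7.** *If the $c_i$ are distinct modulo $\langle p,q\rangle$, then the monomials $\prod_i\Gamma(c_i\zeta)^{n_i}$ are linearly independent over $\mathbb K$.*

*Proof.* Take a shortest relation, divide by one term, apply $\varsigma$ and subtract. Every remaining term must be $\varsigma$-invariant. So some nontrivial monomial $g$ lies in $\mathbb K$. Note that $\varsigma g/g\in\Theta$.

We remove the generators $\psi$ of $\mathbb K$ one at a time. Write $\mathbb K=\mathbb K_0(\psi)$ with $\psi\notin\mathbb K_0$. We have $\varsigma\psi-\psi\in\Theta$, so $\varsigma$ acts on $\mathbb K_0[X]$ with $X\mapsto X+\varsigma\psi-\psi$.

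No monic polynomial $X^e+AX^{e-1}+\cdots$ with $e>0$ is invariant. Otherwise $\psi+A/e$ would be $\varsigma$-invariant, and so $\psi\in\mathbb K_0$. Hence $\psi$ is transcendental over $\mathbb K_0$. The coprime monic numerator and denominator of $g$ are invariant, so both equal $1$. Thus $g\in\mathbb K_0$.

It follows that $g\in\Theta$. By Jensen's formula, $g$ then has $O(\log R)$ zeros and poles in $1/R<|\zeta|<R$. But a nontrivial monomial has $\gg\log^2R$ of them. ∎

### 6.4 Conclusion

Suppose $(*)$ holds. By symmetry we may assume $N\le dF/2$.

Assign to each flavour either $\mathbf n$ or a small class, with total size $N$. We require flavour 1 to receive $\mathbf n$, and at least one flavour to receive a small class. This is possible in type $D$ because
$$5r+1\le N\le3rF\le5r+1+(3r+2)(F-1).$$
It is possible in type $E_7$ because the intervals $[24j,\,24j+11(F-j)]$, for $1\le j\le F-2$, cover $[24,15F]$. In both cases the sizes are not all equal.

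Let $v_\alpha$ be the lowest term of $\nu(\omega)$ in the class assigned to flavour $\alpha$. Let $Z_0$ be the product of the corresponding points. Among configurations with these classes and product $Z_0$, the total residue is
$$\mathcal W_\ell(v_1\otimes\cdots\otimes v_F).$$
This equals $Z_0^\ell$ times a polynomial in $\ell$. Each oscillator $e_m(-1)$ contributes $\ell$ at leading order. So the leading coefficient is a nonzero multiple of the constant term of the unit power series in Lemma 2. In particular, the polynomial is nonzero.

By Lemma 1(b), the full residue sums at $Z_0$ on the two sides of $(*)$ agree. Put $s_1=\zeta$ and $s_2=c/\zeta$, keeping the other parameters fixed. Since $F\ge3$, the constant $c$ can be chosen generically.

For each $g\in G$, fix a representative in $\Lambda$. A residue on the left with classes $(\mathbf n_\alpha)$ is an element of a field $\mathbb K$ as above, multiplied by
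$$\prod_\alpha\prod_{g\in G}\big(\Gamma(\zeta u_\alpha g)\,\Gamma(cu_\alpha g/\zeta)\big)^{\mathbf n_\alpha(g)}.$$
A residue on the right with classes $(\mathbf n'_\alpha)$, including the factor $M$, has the same form with $\mathbf n_\alpha=[H]-\mathbf n_\alpha'$.

By Lemma 7, the two sides must agree separately for each tuple of classes. For our tuple the left side is nonzero, while the right side is zero by §6.2. This contradiction proves Theorem B. ∎

**Remark.** Theorem B does not decide $F=2$ or the ranks outside its stated ranges. It is a theorem about integrals. Under the usual principle that dual theories have equal analytically continued indices, it rules out the even-$k$ and $E_7$ dualities with their proposed field content.
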